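\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tef}{transcendental entire function}
\newcommand{\sw}{spider's web}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Gaps, growth and spiders' webs]{Gaps, growth and fast escaping spiders' webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rippon and Stallard proved that the fast escaping set of a \tef\ is a \sw\ if the function has very small growth, or if it has finite order, Fabry gaps and regular growth. We determine exactly which combinations of a set of exponents and an upper bound on the growth force this structure. No regularity is required of the function or of its exponents. For functions of finite order, it turns out that Fabry gaps alone are not enough, but a very slightly stronger gap condition is. The positive results rest on a lower bound for lacunary polynomials on arbitrary curves.
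\end{abstract}

\maketitle

\section{Introduction}

For a \tef\ $f$, write $f^n$ for the $n$th iterate and $M(r)=M(r,f)$ for the maximum of $|f|$ on $\{z:|z|=r\}$. Fix $R>0$ with $M(r)>r$ for $r\ge R$. The {\it fast escaping set}, introduced in~\cite{BH}, is
\[
A(f)=\bigcup_{L\ge0}f^{-L}(A_R(f)),\quad A_R(f)=\{z:|f^n(z)|\ge M^n(R)\text{ for all }n\ge 1\}.
\]
It does not depend on $R$, and it is a non-empty subset of the escaping set $I(f)=\{z:f^n(z)\to\infty\}$. A survey of these sets is given in~\cite{BR}.

A connected set is called a {\it \sw} if it contains the boundaries of an increasing sequence of bounded simply connected domains which exhaust~$\C$. Rippon and Stallard~\cite[Theorems 1.4 and 1.5]{RS12} showed that, when $A_R(f)$ is a \sw, the same is true of $A(f)$ and $I(f)$, and every Fatou component of $f$ is bounded.

The subject of this paper is their result~\cite[Theorem 1.9]{RS12} on when $A_R(f)$ is a \sw. Let $\Lambda=\{\lambda_1<\lambda_2<\cdots\}$ be an infinite subset of $\N=\{1,2,\ldots\}$. We say that $f$ has {\it exponents in} $\Lambda$ if
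\[
f(z)=a_0+\sum_{\lambda\in\Lambda}a_\lambda z^\lambda ,
\]
and that $f$ has {\it Fabry gaps} if also $\lambda_k/k\to\infty$. We say that $f$ has {\it regular growth}, with exponent $m>1$, if there is a sequence $(r_n)$ such that
\begin{equation}\label{reg}
r_n>M^n(R)\quad\text{and}\quad M(r_n)\ge r_{n+1}^m,\quad\text{for }n\ge0 .
\end{equation}

Part (d) of \cite[Theorem 1.9]{RS12} gives a \sw\ for functions with finite order, Fabry gaps and regular growth. Finite order can be dropped if $\lambda_k>k\log k(\log\log k)^\alpha$ for some $\alpha>2$; see~\cite[Section 8]{RS12} and the examples of Sixsmith~\cite{Si}. These results use minimum modulus theorems of Fuchs~\cite{F} and Hayman~\cite{H}, and they all assume regular growth. Part (b) assumes instead that the growth is very small. It was sharpened in~\cite{RS13}, where the condition
\begin{equation}\label{small}
\sum_n\ \max_{M^n(R)\le r\le M^{n+1}(R)}\frac{\log\log M(r)}{\log r}<\infty
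\end{equation}
was shown to be sufficient, and functions of order zero were constructed for which $A(f)$ is not a \sw.

Our main result is a necessary and sufficient condition which takes account of gaps and growth together. Put
\[
S(x)=\sum_{\lambda\in\Lambda,\ \lambda\le x}\frac1\lambda .
\]
By a {\it growth function} we mean a function $\Phi$ on $[T,\infty)$, where $T\ge e$, such that $\log\Phi(r)/\log r$ is non-decreasing, is at least $2$, and tends to~$\infty$. Let $\EE(\Lambda,\Phi)$ be the class of \tef s $f$ with exponents in $\Lambda$ such that $M(r,f)\le\Phi(r)$ for large $r$.

\begin{theorem}\label{main}
Let $\Lambda\subset\N$ be infinite, let $\Phi$ be a growth function on $[T,\infty)$, and put
\[
T_n=\Phi^n(T),\qquad \delta_n=\sup_{T_n\le r\le T_{n+1}}\frac{S(\log\Phi(r))}{\log r}.
\]
\begin{itemize}
\item[(a)] If $\sum\delta_n<\infty$, then $A_R(f)$ is a \sw\ for every $f\in\EE(\Lambda,\Phi)$.
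\item[(b)] If $\sum\delta_n=\infty$, then there exists $f\in\EE(\Lambda,\Phi)$, with real coefficients, such that $A(f)\cap\R=\emptyset$. In particular, $A(f)$ is disconnected and $A_R(f)$ is not a \sw.
\end{itemize}
\end{theorem}

Taking $\Lambda=\N$ and $\Phi=M$ in part (a), we recover the sufficiency of~\eqref{small}. At the other extreme, $\sum\delta_n$ converges for every $\Phi$ exactly when $\sum1/\lambda_k<\infty$. The case of finite order lies between these two, and here the criterion does not depend on the order. Write $E_n=\exp^n(1)$.

\begin{corollary}\label{finite}
Let $\Lambda\subset\N$ be infinite. Then $A_R(f)$ is a \sw\ for every \tef\ $f$ of finite order with exponents in $\Lambda$ if and only if
\begin{equation}\label{tower}
\sum_{n\ge1}\ \sup_{E_n\le x\le E_{n+1}}\frac{S(x)}{\log x}<\infty .
\end{equation}
If \eqref{tower} fails, then there are counterexamples of arbitrarily small order.
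\end{corollary}

This settles the role of regular growth in \cite[Theorem 1.9(d)]{RS12}. Let $\log^*x$ be the least $n\ge1$ such that $E_n\ge x$.

\begin{corollary}\label{fabry}
\begin{itemize}
\item[(a)] Let $f$ be a \tef\ of finite order whose exponents satisfy $\lambda_k\ge k(\log^*k)^\alpha$ for some $\alpha>1$ and all large $k$. Then $A_R(f)$ is a \sw.
\item[(b)] This is false for $\alpha=1$. In particular, there is a function of finite order with Fabry gaps for which $A(f)$ is not a \sw.
\end{itemize}
\end{corollary}

If regular growth is kept as a hypothesis, then Fabry gaps can be replaced by small logarithmic density. Note that $\Delta=0$ below whenever $f$ has Fabry gaps.

\begin{theorem}\label{regular}
There is an absolute constant $c>0$ with the following property. Let $f$ be a \tef\ of finite order $\rho$, with exponents in $\Lambda$ and with regular growth of exponent $m$. Put $\Delta=\limsup_{x\to\infty}S(x)/\log x$. If $\rho\Delta<c(1-1/m)$, then $A_R(f)$ is a \sw.
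\end{theorem}

We do not use the minimum modulus. Our loops are level curves of~$f$, and we locate them by means of the following inequality.

\begin{theorem}\label{curve}
There is an absolute constant $C$ with the following property. Let $P(z)=\sum a_\lambda z^\lambda$ and $S=\sum1/\lambda$, where $\lambda$ runs through a finite subset of $\N$, and let $r>0$. If $\Gamma$ is a curve joining $\{z:|z|=r\}$ to $\{z:|z|=re^{C(1+S)}\}$, then
\[
\max_{z\in\Gamma}|P(z)|\ge M(r,P).
\]
\end{theorem}

For radial segments, estimates of this kind belong to the classical theory of M\"untz polynomials~\cite{BE} and to the work of Macintyre~\cite{Ma}. For results on general curves, see Korevaar and Dixon~\cite{KD}, who impose a further condition on the exponents, and Gaisin~\cite{Ga}. Theorem~\ref{curve} implies Macintyre's conjecture that a \tef\ with $\sum1/\lambda_k<\infty$ is unbounded on every curve to $\infty$. What matters for Theorem~\ref{main}, however, is the linear dependence on $S$ when $S$ is large.

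Section 2 contains some preliminary results, and Section 3 contains the main estimate. In Section 4 we prove Theorem~\ref{curve}, Theorem~\ref{main} part~(a) and Theorem~\ref{regular}. Part (b) of Theorem~\ref{main} is proved in Section~5, and the corollaries are proved in Section 6.

\section{Preliminary results}

We write $D(a,s)=\{z:|z-a|<s\}$. For a \tef\ $f$ we have $\log M(r)/\log r\to\infty$ and $M(er)/M(r)\to\infty$ as $r\to\infty$, and
\begin{equation}\label{convex}
M(r^\alpha)\ge M(r)^\alpha,\quad\text{for large $r$ and all }\alpha\ge1;
\end{equation}
see \cite[Section 2]{RS12}. Let $G(r)$ be the component of $\{z:|f(z)|<M(r)\}$ that contains $D(0,r)$.

\begin{lemma}\label{web}
Suppose that there are sequences $(r_n)$ and $(s_n)$ such that, for all $n\ge N$,
\[
r_n\ge M^n(R),\qquad G(r_n)\subset D(0,s_n),\qquad s_{n+1}\le M(r_n).
\]
Then $A_R(f)$ is a \sw.
\end{lemma}

\begin{proof}
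By \cite[Theorem 8.1]{RS12}, $A_R(f)$ is a \sw\ if there are bounded simply connected domains $G_n\supset D(0,M^n(R))$, $n\ge0$, such that $G_{n+1}$ lies in a bounded component of $\C\setminus f(\partial G_n)$. By \cite[Lemma 7.1(d)]{RS12}, we may replace $R$ by $M^N(R)$. Now take $G_n=G(r_{n+N})$. This domain is simply connected, by the maximum principle, and $f$ maps it properly onto $D(0,M(r_{n+N}))$.
\end{proof}

Next we state a standard consequence of Beurling's projection theorem; see \cite[Section III.9]{GM}.

\begin{lemma}\label{beurling}
There is an absolute constant $C_0\ge1$ with the following property. Let $0<s_1<s_2$ and let $U\subset D(0,s_2)$ be an open set that contains none of the circles $\{z:|z|=s\}$, $s_1<s<s_2$. Let $v\ge0$ be subharmonic in $U$ and continuous on $\overline U$, with $v=0$ on $\partial U\cap D(0,s_2)$. Then $v\le C_0(s_1/s_2)^{1/2}\sup_Uv$ on $U\cap D(0,s_1)$.
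\end{lemma}

We shall remove terms from an exponential sum by applying first order differential operators. This is a familiar device, used for example by Nazarov~\cite{N}. For $\omega=e^{\pm i\pi/4}$ and $\lambda>0$, put $\LL_\lambda G=G-G'/(\lambda\omega)$, so that $\LL_\lambda$ annihilates $e^{\lambda\omega\zeta}$.

\begin{lemma}\label{ode}
Let $g:[\alpha,\beta]\to\C$ be Lipschitz, with $|g'|\le4/3$ and $\re(\omega g')\ge1/3$ almost everywhere. Let $\tau\ge0$, let $\mu_1,\ldots,\mu_n\ge6\tau$ be positive, let $G_0$ be entire, and put $G_i=\LL_{\mu_i}G_{i-1}$. If $|G_i(g(\beta))|\le E$ for $0\le i<n$, and $|G_n\circ g|\le\eps$, then
\[
|G_0(g(x))|\le9^n\max\{\eps,Ee^{-\tau(\beta-x)}\},\quad\text{for }\alpha\le x\le\beta .
\]
\end{lemma}

\begin{proof}
Denote the maximum by $\varphi(x)$, and let $\mu=\mu_i$. Then $E\le\varphi(\beta)$, and $\varphi(t)\le e^{\mu(t-x)/6}\varphi(x)$ for $t\ge x$. Also,
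\[
G_{i-1}(g(x))=e^{\mu\omega(g(x)-g(\beta))}G_{i-1}(g(\beta))+\mu\omega\int_x^\beta e^{\mu\omega(g(x)-g(t))}G_i(g(t))g'(t)\,dt,
\]
and $|e^{\mu\omega(g(x)-g(t))}|\le e^{-\mu(t-x)/3}$. So $|G_i\circ g|\le N\varphi$ implies that $|G_{i-1}\circ g|\le(1+8N)\varphi$. The result follows by induction, starting from $|G_n\circ g|\le\varphi$.
\end{proof}

Finally, we need an estimate for a product.

\begin{lemma}\label{product}
Let $\lambda\in\N$ and let $B$ be a finite subset of $\N\setminus\{\lambda\}$. Then
\[
\prod_{\mu\in B}\frac{\mu+3\lambda}{|\mu-\lambda|}\le\exp\Bigl(6\lambda+8\lambda\sum_{\mu\in B,\ \mu>\lambda}\frac1\mu\Bigr).
\]
\end{lemma}

\begin{proof}
A factor with $\mu>2\lambda$ is at most $1+8\lambda/\mu$. A factor with $\mu\le2\lambda$ is at most $5\lambda/|\mu-\lambda|$, so the product of these factors is at most $(5\lambda)^{2\lambda}/(\lambda!)^2\le(5e)^{2\lambda}\le e^{6\lambda}$.
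\end{proof}

\section{Exponential sums that are bounded on a curve}

In this section $\Lambda$ is a non-empty {\it finite} subset of $\N$, $S=\sum_{\lambda\in\Lambda}1/\lambda$, $\omega=e^{\pm i\pi/4}$ and
\[
F(\zeta)=\sum_{\lambda\in\Lambda}c_\lambda e^{\lambda\omega\zeta},\qquad u=\log^+|F| .
\]

\begin{theorem}\label{ray}
There is an absolute constant $C_1$ with the following property. Let $\gamma$ be a simple polygonal arc which joins the two edges of the strip $\Sigma=\{\zeta:|\im\zeta|<C_1S\}$ and otherwise lies in $\Sigma$. If $|F|\le1$ on $\gamma$, then $|F|\le e^{14S}$ on $(-\infty,\min(\gamma\cap\R)]$.
\end{theorem}

We prove a decreasing sequence of bounds for $u$ on horizontal rays in a decreasing sequence of strips. Near $\gamma$, each bound is improved by Lemma~\ref{beurling}. The improvement is carried to the left along the ray by Lemma~\ref{ode}, once we know that the terms with large $\lambda$ are negligible there. Most of the work lies in establishing this last point.

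We begin with some notation. For $k\ge0$, let $\nu_k=16^k$, let $\Lambda_k=\Lambda\cap[1,\nu_k]$, and let $n_k$ be the number of elements of $\Lambda_k$. Put
\[
d_k=\sum_{\lambda\in\Lambda_k}(\lambda\nu_k)^{-1/2},\qquad
\eta_k=\sum_{l\ge0}\frac{d_l}{(1+|l-k|)^{3/2}},\qquad U_k=10\nu_k\eta_k .
\]
Then $\sum d_k\le4S/3$ and $\eta_k/3\le\eta_{k+1}\le3\eta_k$. Since the sum of $(1+|l|)^{-3/2}$ over all integers $l$ is less than $5$, we have
\begin{equation}\label{basic}
\sum_k\eta_k\le7S,\quad U_0\le14S,\quad n_k\le\nu_k\eta_k,\quad5U_k\le U_{k+1}\le50U_k .
\end{equation}
Also, for $N\ge1$,
\begin{equation}\label{slow}
\sum_{k=j}^{j+N}\eta_k\le10N^{3/2}\eta_i,\quad\text{for }j\le i\le j+N .
\end{equation}
Indeed, if $|i-k|\le N$, then
\[
\Bigl(\frac{1+|l-i|}{1+|l-k|}\Bigr)^{3/2}\le\sqrt2\Bigl(1+\frac{N^{3/2}}{(1+|l-k|)^{3/2}}\Bigr),
\]
and \eqref{slow} follows on summing over $k$ and comparing the coefficients of $d_l$.

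For $B\subset\Lambda$, let $\LL_B=\prod_{\lambda\in B}\LL_\lambda$, and put $F_k=\LL_{\Lambda_k}F$. Thus $F_k\equiv0$ for large~$k$. If $B\subset\Lambda_k$ and $s>0$, then
\begin{equation}\label{cauchy}
\log|\LL_BF(\zeta)|\le\sup_{D(\zeta,s)}u+\nu_k\eta_k(\eta_k/s)^{1/2}.
\end{equation}
To see this, apply Cauchy's estimate once for each factor, reducing the radius by $s/n_k$ each time. The total loss is at most
\[
\sum_{\lambda\in\Lambda_k}\log\Bigl(1+\frac{n_k}{s\lambda}\Bigr)\le\sum_{\lambda\in\Lambda_k}\Bigl(\frac{n_k}{s\lambda}\Bigr)^{1/2}=\Bigl(\frac{n_k\nu_k}s\Bigr)^{1/2}d_k .
\]

Let $K_1=6(200C_0)^2$, and let $K\ge1$ be an absolute constant which will be chosen in the proof of Lemma~\ref{tame}. Put
\[
C_1=8K_1K,\qquad Y_j=K_1K\sum_{k<j}\eta_k ,
\]
so $0=Y_0<Y_1<\cdots<C_1S$. Let $\Omega$ be the left-hand component of $\Sigma\setminus\gamma$. It is simply connected, and $F(\zeta)\to0$ as $\zeta\to\infty$ in $\Omega$. Let $\ell(y)$ be the open horizontal ray at height $y$ which runs from $-\infty$ to its first meeting with $\gamma$. We shall prove that
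\begin{equation}\label{claim}
u\le U_j\quad\text{on }\ell(Y_j)\cup\ell(-Y_j),\quad\text{for }j\ge0 .
\end{equation}
The case $j=0$ gives Theorem~\ref{ray}.

Since $U_j\to\infty$, \eqref{claim} holds for large $j$. For the rest of the section, we suppose that $j$ is the largest index for which it fails. Then one of the two rays, $\ell$ say, contains a point $z_0$ with $u(z_0)>U_j$. After a vertical translation, which changes only the coefficients of $F$, we have $\ell=(-\infty,p)\subset\R$. Put
\[
w_m=K(\eta_j+\cdots+\eta_{j+m-1}),\quad\text{for }m\ge1,
\]
so that $\eta_j\le w_1\le w_m\le3^mw_1$.

For $x\in\ell$, let $\Omega(x,s)$ be the component of $D(x,s)\setminus\gamma$ that contains $x$. Let $V(x,s)$ be the supremum of $u$ on $\Omega(x,s)$ if $\Omega(x,s)\subset\Omega$, and let $V(x,s)=\infty$ otherwise. The two rays in \eqref{claim} with index $j+m$, together with a subarc of $\gamma$, bound a subdomain of $\Omega$ that contains $\Omega(x,K_1w_m)$. So the maximum principle gives
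\begin{equation}\label{hyp}
V(x,K_1w_m)\le U_{j+m},\quad\text{for }x\in\ell,\ m\ge1 .
\end{equation}

Let $a(x)$ and $b(x)$ be the distances from $x$ to $\gamma\cap\{\im\zeta\ge0\}$ and to $\gamma\cap\{\im\zeta\le0\}$, and put
\[
r(x)=\max\{a(x),b(x)\},\qquad W(x)=V(x,6r(x)).
\]
The function $r$ is $1$-Lipschitz, $r(x)\le p-x$, and $r(x)\to\infty$ as $x\to-\infty$. It measures the opening in $\gamma$ through which $\ell$ passes at $x$.

\begin{lemma}\label{shield}
Let $x\in\ell$.
\begin{itemize}
\item[(a)] If $\dist(x,\gamma)\le s_1<s_2$, then $V(x,s_1)\le C_0(s_1/s_2)^{1/2}V(x,s_2)$.
\item[(b)] If $x<x'<p$ and $s\le(x'-x)/2$, then
\[
V(x',s)\le\min\Bigl\{1,\,2C_0\Bigl(\frac{r(x)}{x'-x}\Bigr)^{1/2}\Bigr\}W(x).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that the right-hand sides are finite.

{\it (a)} Since $\Omega$ is simply connected, it contains no circle about $x$ of radius greater than $s_1$. So Lemma~\ref{beurling} applies to $\Omega(x,s_2)$.

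{\it (b)} Write $r=r(x)$. If $x'-x\le4r$, then the minimum is $1$ and $\Omega(x',s)\subset\Omega(x,6r)$. So suppose that $x'-x>4r$. Let $\sigma$ be the component of $\{\zeta:|\zeta-x|=2r\}\setminus\gamma$ that contains $x-2r$. Then $\sigma\subset\Omega(x,6r)\subset\Omega$. Also $x+2r\notin\sigma$. For otherwise $\Omega$ would contain the boundary of the upper or lower half of $D(x,2r)$, and hence the closed half-disc, contrary to the definition of $r$.

Thus $\sigma$ is a cross-cut of $\Omega$, with ends on $\gamma$, which $\ell$ crosses exactly once. It cuts off a bounded Jordan domain $G\subset\Omega$ with $\partial G\subset\sigma\cup\gamma$ and $(x-2r,p)\subset G$. By the maximum principle, $u\le W(x)$ in $G$. All points of $\Omega(x',s)$ are at distance more than $(x'-x)/2>2r$ from $x$, so $\Omega(x',s)\subset G$. This gives the first bound. The domain $G$ contains no circle about $x$ of radius greater than $2r$. So the second bound follows from Lemma~\ref{beurling}, applied to the image of $G\setminus\overline D(x,2r)$ under $\zeta\mapsto1/(\zeta-x)$.
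\end{proof}

We now show that, because $u(z_0)$ is large, $\ell$ cannot have passed through many narrow openings.

\begin{lemma}\label{openings}
There is a point $z\in(z_0,p)$ with the following properties, where $C_2$ is an absolute constant that does not depend on $K$.
\begin{itemize}
\item[(a)] $\sup_{D(z,\eta_j)}u=U_j/2$, and $\dist(x,\gamma)>w_1$ for $z_0\le x\le z$.
\item[(b)] $z+w_1<p$, and $r(x)>w_1$ and $W(x)\ge U_j/2$ for $x\le z+w_1$.
\item[(c)] If $\xi<z+w_1$ and $r(\xi)=w_m$, then
\[
\max_{[\xi,z+w_1]}r\le e^{C_2m}w_1\quad\text{and}\quad\int_\xi^{z+w_1}\frac{dx}{r(x)}\le C_2m .
\]
\end{itemize}
\end{lemma}

\begin{proof}
{\it (a)} By Lemma~\ref{shield} part (a), \eqref{hyp} and the choice of $K_1$,
\begin{equation}\label{near}
V(x,6w_1)\le U_{j+1}/200\le U_j/4,\quad\text{if }x\in\ell\text{ and }\dist(x,\gamma)\le w_1 .
\end{equation}
Hence $\dist(z_0,\gamma)>w_1$. Let $z_1$ be the first point to the right of $z_0$ at distance $w_1$ from $\gamma$. The continuous function $x\mapsto\sup_{D(x,\eta_j)}u$ exceeds $U_j$ at $z_0$ and is at most $U_j/4$ at $z_1$. So it equals $U_j/2$ at some $z\in(z_0,z_1)$.

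{\it (b)} For $x\in\ell$ with $x\le z+w_1$, we have
\[
U_j/2=V(z,\eta_j)\le V(x,6\max\{r(x),w_1\}).
\]
This follows from Lemma~\ref{shield} part (b) if $x\le z-2\eta_j$, and by inclusion otherwise. By \eqref{near}, we must have $r(x)>w_1$, and so $W(x)\ge U_j/2$. Since $r(x)\to0$ as $x\to p$, we also have $z+w_1<p$.

{\it (c)} By \eqref{hyp}, $W(\xi)\le U_{j+m}\le50^mU_j$. If $z-\xi\ge2\eta_j$, then Lemma~\ref{shield} part (b) gives $z-\xi\le16C_0^2\,2500^mw_m$. Since $r$ is $1$-Lipschitz, the first estimate follows.

For the second estimate, fix an absolute constant $K_0>12$ such that
\[
C_0^{-1}(K_0/12)^{1/2}\ge(2(K_0+1))^{1/4},
\]
and put $\Psi(y)=r(y)^{-1/4}\inf_{x\le y}W(x)$. If $x\le y-K_0r(y)$, then the two parts of Lemma~\ref{shield} give
\begin{equation}\label{gain}
W(y)\le C_0(12/K_0)^{1/2}V(y,K_0r(y)/2)\le C_0(12/K_0)^{1/2}W(x).
\end{equation}
Let $y_0=z+w_1$, and let $y_{i+1}$ be the largest $x<y_i$ such that $r(x)=r(y_i)/2$ or $x=y_i-K_0r(y_i)$. The integral of $1/r$ over $[y_{i+1},y_i]$ is at most $2K_0$. Moreover, $\Psi(y_{i+1})\ge2^{1/4}\Psi(y_i)$. This is clear in the first case. In the second, it follows from \eqref{gain}, because $r(y_{i+1})\le(K_0+1)r(y_i)$. So, if $y_N\ge\xi$, then part (b) gives
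\[
2^{N/4}\le\frac{\Psi(y_N)}{\Psi(y_0)}\le2\cdot50^m\Bigl(\frac{r(y_0)}{w_1}\Bigr)^{1/4}.
\]
By the first estimate, $N$ is at most an absolute constant times $m$. The second estimate follows, after increasing $C_2$.
\end{proof}

The ray $\ell$ may pass very close to $\gamma$ on one side, so we now move it away. A {\it width} on $(-\infty,t]$, where $t<p$, is a $1$-Lipschitz function $\rho$ with $0<\rho\le r$. Given a width, put
\[
c_\rho(x)=x+\frac i4\bigl(\min\{a(x),\rho(x)\}-\min\{b(x),\rho(x)\}\bigr).
\]
Then $\im c_\rho$ is $\frac12$-Lipschitz, and
\begin{equation}\label{disc}
D(c_\rho(x),\rho(x)/10)\subset\Omega(x,3\rho(x)/8).
\end{equation}
To check \eqref{disc}, we may assume that $a(x)\ge\rho(x)$. If $b(x)\le\rho(x)/2$, then the disc lies in the upper half of $D(x,3\rho(x)/8)$, which misses $\gamma$. Otherwise it lies in $D(x,\rho(x)/4)$, which then misses $\gamma$.

For $k\ge j$, put
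\[
\theta=1/400,\qquad N_k=10^4(1+k-j)^{1/2}U_k,\qquad h_k=18N_k/\nu_k ,
\]
and let $\PP(k,\rho,\beta)$ be the statement that
\[
|F_k|\le e^{-N_k}\quad\text{on }\overline D(c_\rho(x),\theta\rho(x)),\quad\text{for all }x\le\beta .
\]

\begin{lemma}\label{step}
Let $m\ge1$ and $k\ge j+2m-2$. Let $\rho$ and $\tilde\rho$ be widths on $(-\infty,t]$ such that, for $x\le t$,
\[
(1-\theta)\rho(x)\le\tilde\rho(x)\le\rho(x),\quad m\rho(x)\ge20\eta_{k+1},\quad V(x,3\rho(x)/8)\le U_{j+2m}.
\]
Let $\beta\le t$ and $\beta'=\min\{\beta+\theta\rho(\beta),t\}$. Then $\PP(k+1,\rho,\beta)$ implies $\PP(k,\tilde\rho,\beta'-h_k)$.
\end{lemma}

\begin{proof}
Let $x\le\beta$ and $B\subset\Lambda_{k+1}$. By \eqref{disc}, and \eqref{cauchy} with $s=\rho(x)/20$,
\begin{equation}\label{upper}
\log|\LL_BF|\le U_{k+2}+\tfrac1{10}m^{1/2}U_{k+1}\le N_k\quad\text{on }D(c_\rho(x),\rho(x)/20).
\end{equation}
Apply the three circles theorem with radii $\theta\rho(x)$, $4\theta\rho(x)$ and $16\theta\rho(x)$. Since $N_{k+1}\ge5N_k$, we obtain
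\begin{equation}\label{three}
\log|F_{k+1}|\le\tfrac12(N_k-N_{k+1})\le-2N_k\quad\text{on }\overline D(c_\rho(x),4\theta\rho(x)).
\end{equation}

Now let $|v|\le\theta$, and consider the path $g(x')=c_{\tilde\rho}(x')+v\tilde\rho(x')$, $x'\le\beta'$. Its derivative satisfies the conditions of Lemma~\ref{ode}. If $x=\min\{x',\beta\}$, then $|x'-x|\le\theta\rho(x)$, and so
\[
|g(x')-c_\rho(x)|\le\theta\rho(x')+\tfrac12\theta\rho(x')+\tfrac32|x'-x|\le4\theta\rho(x).
\]
Thus \eqref{upper} and \eqref{three} hold along the path. Apply Lemma~\ref{ode} to $G_0=F_k$ and the elements of $\Lambda_{k+1}\setminus\Lambda_k$, with $\tau=\nu_k/6$, $E=e^{N_k}$ and $\eps=e^{-2N_k}$. Since $\tau h_k=3N_k$, we find that
\[
\log|F_k(g(x'))|\le n_{k+1}\log9-2N_k\le-N_k,\quad\text{for }x'\le\beta'-h_k .\qedhere
\]
\end{proof}

Repeated use of Lemma~\ref{step} takes us from large $k$ down to $k=j$.

\begin{lemma}\label{tame}
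If $K$ is suitably chosen, then $\PP(j,w_1,z)$ holds.
\end{lemma}

\begin{proof}
Fix an integer $q\ge3(2C_2+3)/\theta+2$, and put $K=10^8q^2$. One of $\eta_j,\ldots,\eta_{j+m-1}$ is at most $w_m/(Km)$. So, by \eqref{slow},
\begin{equation}\label{retreat}
\sum_{k=j}^{j+2qm}h_k\le18\cdot10^5(3qm)^{1/2}\cdot10(2qm)^{3/2}\frac{w_m}{Km}\le mw_m,\quad\text{for }m\ge1 .
\end{equation}
Let $\xi_m$ be the leftmost point of $\ell$ at which $r=w_m$, and put
\[
t_m=\min\{\xi_m,z+w_1\},\qquad k_m=j+q(m-1).
\]
The constant $w_m$ is a width on $(-\infty,t_m]$. Let $\PP_m$ denote the statement $\PP(k_m,w_m,t_m-mw_m)$. It holds for large $m$, since then $F_{k_m}\equiv0$. By Lemma~\ref{openings} part (b), $t_1=z+w_1$, so $\PP_1$ is the required statement. It is therefore enough to show that $\PP_{2m}$ implies $\PP_m$.

Define a width $\rho^*\ge w_m$ on $(-\infty,t_m]$ by putting $\rho^*(x)=w_{2m}$ for $x\le\xi_{2m}$, and $\rho^*(x)=r(x)$ otherwise. We claim that
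\begin{equation}\label{star}
V(x,3\rho^*(x)/8)\le U_{j+2m},\quad\text{for }x\le t_m .
\end{equation}
If $\rho^*(x)\le4w_{2m}$, then this follows from \eqref{hyp}. Otherwise, we have $4w_{2m}<r(x)\le w_{2m}+x-\xi_{2m}$, so $3r(x)/8\le(x-\xi_{2m})/2$. Then \eqref{star} follows from Lemma~\ref{shield} part (b), because $W(\xi_{2m})\le U_{j+2m}$.

Put $\beta_0=t_{2m}-2mw_{2m}$, so that $\PP_{2m}$ is the statement $\PP(k_{2m},\rho^*,\beta_0)$, and put $J(\beta)=\int_\beta^{t_m}dx/\rho^*(x)$. Then
\begin{equation}\label{length}
J(\beta_0)\le(2C_2+2)m\quad\text{and}\quad\sup\rho^*\le e^{(2C_2+3)m}w_m .
\end{equation}
This follows from Lemma~\ref{openings} part (c) if $\xi_{2m}<z+w_1$. Otherwise $t_{2m}=t_m$ and $\rho^*\equiv w_{2m}$, and \eqref{length} is clear.

We now apply Lemma~\ref{step} with $t=t_m$, for $k=k_{2m}-1,\ldots,k_m$ in turn. This makes $qm$ steps. All the widths used will lie between $w_m$ and~$\rho^*$. So the hypotheses of the lemma hold, by \eqref{star} and because $20\eta_{k+1}\le h_{k+1}\le mw_m$.

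At first we take $\tilde\rho=\rho=\rho^*$. A step with $\beta'<t_m$ changes $J$ by at most $-\theta/2+h_k/w_m$. By \eqref{retreat} and \eqref{length}, we reach $\beta'=t_m$ within $2(2C_2+3)m/\theta+1$ steps. After that we take $\tilde\rho=\max\{(1-\theta)\rho,w_m\}$. By \eqref{length}, the width becomes identically $w_m$ within $(2C_2+3)m/\theta+1$ further steps. By the choice of $q$, there are enough steps for both phases. Finally, once $\beta'=t_m$ has been reached, \eqref{retreat} shows that $\beta$ never falls below $t_m-mw_m$. Hence $\PP_m$ holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ray}]
By Lemma~\ref{openings} part (a), we have $c_{w_1}(x)=x$ on $[z_0,z]$. So $|F_j|\le1$ on this interval, by Lemma~\ref{tame}. By \eqref{cauchy} with $s=\eta_j$, we have $\log|\LL_BF(z)|\le U_j/2+U_j/10$ for $B\subset\Lambda_j$. Lemma~\ref{ode}, with $G_0=F$, $g(x)=x$ and $\tau=0$, now gives
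\[
u(z_0)\le n_j\log9+\tfrac35U_j<U_j .
\]
This contradicts the choice of $z_0$, and so \eqref{claim} holds.
\end{proof}

\section{Gap series with spiders' webs}

We first pass from a ray to a disc, using the classical Blaschke product argument for M\"untz polynomials.

\begin{proof}[Proof of Theorem~\ref{curve}]
Take $C=22+3C_1$ and $r'=re^{9+22S}$. By scaling, it is enough to show that $M(r,P)<1$ whenever $|P|<1$ on $\Gamma$.

Lift a part of $\Gamma$ by the logarithm and approximate it. This gives a simple polygonal arc in $\{w:\re w>\log r'\}$ on which $|P(e^w)|<1$, and whose endpoints satisfy $|w'-w''|\ge3C_1S$. For one of the two choices of $\omega$, we have $|\im((w'-w'')/\omega)|>2C_1S$. Substitute $w=(w'+w'')/2+\omega\zeta$ and apply Theorem~\ref{ray} to a subarc. We obtain a point $w^*$ with $\re w^*>\log r'$ such that $|P(e^{w^*-\omega t})|\le e^{14S}$ for $t\ge0$. Hence the function
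\[
\int_0^\infty P(e^{w^*-\omega t})e^{-(1+s)t}\,dt=\sum_\lambda\frac{a_\lambda e^{\lambda w^*}}{s+1+\lambda\omega}
\]
has modulus at most $e^{14S}$ for $\re s=0$.

Multiply the right-hand side by $\prod_\lambda(s+1+\lambda\omega)/(s-1-\lambda\overline\omega)$, which has modulus $1$ for $\re s=0$. The resulting rational function is analytic for $\re s\le0$ and vanishes at $\infty$, so it is bounded there by $e^{14S}$. Evaluating it at $s=-1-\lambda\omega$ and using Lemma~\ref{product}, we get
\[
|a_\lambda|(r')^\lambda\le4\lambda e^{14S}\prod_{\mu\ne\lambda}\frac{\mu+3\lambda}{|\mu-\lambda|}\le e^{\lambda(8+22S)},
\]
where $\mu$ runs through the other exponents. So $M(r,P)\le\sum_{\lambda\ge1}e^{-\lambda}<1$.
\end{proof}

From now on $\Lambda$ is again infinite.

\begin{lemma}\label{loops}
Let $f$ be a \tef\ with exponents in $\Lambda$, and put $\sigma(s)=(C+2)(1+S(\log M(s)))$. There exists $r_0>0$ such that $G(r)\subset D(0,s)$ whenever $r_0\le r\le se^{-\sigma(s)}$.
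\end{lemma}

\begin{proof}
Let $P$ be the sum of the terms of $f$ with $1\le\lambda\le\log M(s)$. By Cauchy's estimate,
\[
|f(z)-P(z)|\le|a_0|+M(s)\sum_{\lambda>\log M(s)}e^{-\lambda}\le|a_0|+2,\quad\text{for }|z|\le s/e .
\]
If $G(r)\not\subset D(0,s)$, then $G(r)$ contains a curve in $\overline D(0,s/e)$ from $0$ to $\{z:|z|=s/e\}$. On this curve, $|P|\le M(r)+|a_0|+2$. Theorem~\ref{curve}, with $er$ in place of $r$, then gives $M(er)\le M(r)+2|a_0|+4$. This is false for large $r$.
\end{proof}

The last part of the next proof follows the argument for \cite[Theorem 1.1]{RS13}.

\begin{proof}[Proof of Theorem~\ref{main} part (a)]
Let $f\in\EE(\Lambda,\Phi)$, and put
\[
R_k=M^k(R),\qquad\eps_k=\sup_{R_k\le s\le R_{k+1}}\frac{S(\log M(s))}{\log s}.
\]
For large $k$ we have $R_{k+1}\ge R_k^2$. We first show that $\sum\eps_k<\infty$. Let $n$ be large, and consider those $k$ for which $T_n\le R_k<T_{n+1}$. If $R_{k+2}\le T_{n+1}$, then $\eps_k\le S(\log\Phi(T_n))/\log R_k$, so these $k$ contribute at most $2\delta_n$ in total. There are at most two other values of $k$. For these, $R_{k+1}\le T_{n+2}$ and so $\eps_k\le\delta_n+\delta_{n+1}$. Hence $\sum\eps_k<\infty$.

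The numbers $\eps_k'=(C+2)(\eps_k+1/\log R_k)$ are therefore summable. For large $k$, put
\[
\alpha_k=\prod_{i\ge k}(1-\eps_i')^{-1}\in(1,2),\qquad s_k=R_k^{\alpha_k},\qquad r_k=R_k^{\alpha_{k+1}} .
\]
Then $R_k\le r_k\le s_k\le R_{k+1}$ and $r_k=s_k^{1-\eps_k'}\le s_ke^{-\sigma(s_k)}$. So $G(r_k)\subset D(0,s_k)$, by Lemma~\ref{loops}. Also $M(r_k)\ge R_{k+1}^{\alpha_{k+1}}=s_{k+1}$, by \eqref{convex}. The result follows from Lemma~\ref{web}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
Take $c=1/(C+2)$. We have $S(\log M(s))\le(\rho\Delta+o(1))\log s$, so $\sigma(s)\le(1-1/m)\log s$ for large $s$. By Lemma~\ref{loops}, $G(r)\subset D(0,r^m)$ for large $r$. Now apply Lemma~\ref{web}, with $(r_n)$ as in \eqref{reg} and $s_n=r_n^m$.
\end{proof}

\section{Gap series without spiders' webs}

In this section we suppose that $\sum\delta_n=\infty$ and prove Theorem~\ref{main} part (b). As in \cite[Section 3]{RS13}, the plan is to make the images of real intervals fall behind the iterates of $M$. The examples there are infinite products, which give no control of the exponents. We add polynomials instead, and we also have to steer the intervals to the scales at which $\Lambda$ is dense.

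The series $\sum\delta_n$ still diverges when $\Lambda$ is replaced by either its even part or its odd part. So we may assume that all elements of $\Lambda$ have the same parity.

The building block is essentially the polynomial from von Golitschek's proof of M\"untz's theorem~\cite{vG}.

\begin{lemma}\label{block}
Let $m\in\N$, let $B$ be a finite set of integers greater than $m$, and let $S_B=\sum_{\lambda\in B}1/\lambda$. There is a real polynomial $Q(x)=x^m+\sum_{\lambda\in B}c_\lambda x^\lambda$ such that $|Q|\le e^{-mS_B}$ on $[0,1]$ and $|c_\lambda|\le e^{\lambda(6+8S_B)}$.
\end{lemma}

\begin{proof}
Convolve $e^{-mt}$ on $[0,\infty)$ with all the functions $(\lambda-m)e^{-\lambda t}$, $\lambda\in B$. The result is bounded by $\prod_{\lambda\in B}(1-m/\lambda)\le e^{-mS_B}$. Expanding its Laplace transform in partial fractions, we see that it equals $Q(e^{-t})$, where
\[
c_\lambda=-\prod_{\mu\in B\setminus\{\lambda\}}\frac{\mu-m}{\mu-\lambda}.
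\]
Now apply Lemma~\ref{product}.
\end{proof}

Next we choose the scales and the exponents. Put $\psi(t)=\log\Phi(e^t)$.

\begin{lemma}\label{select}
There is a sequence $\tau_k\to\infty$ such that, with $x_k=\psi(\tau_k)$,
\begin{equation}\label{sparse}
x_k\ge\exp(\tau_k^{1/2}-1)\quad\text{and}\quad\tau_{k+1}\ge\exp(x_k^3),
\end{equation}
and such that $\Lambda\cap[\tau_k,x_k/\tau_k]$ contains a set $B_k$ and elements $\mu_k$, $\mu_k'$, $\mu_k''$ with the following properties:
\begin{itemize}
\item[(a)] $\max B_k<\mu_k<\mu_k'\le2\mu_k$ and $\mu_k''\ge2\mu_k'$;
\item[(b)] the sums $S_k=\sum_{\lambda\in B_k}1/\lambda$ satisfy $S_k\le\tau_k$ and $\sum S_k/\tau_k=\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $n$, choose $t_n\in[\log T_n,\log T_{n+1}]$ with $S(\psi(t_n))/t_n\ge\delta_n/2$. Then $t_n\ge2^n$ and $t_{n+2}\ge\psi(t_n)$. The series $\sum S(\psi(t_n))/t_n$ still diverges after we discard those $n$ for which $S(\psi(t_n))\le t_n^{1/2}$. For the remaining $n$ we have $\psi(t_n)\ge\exp(t_n^{1/2}-1)$, because $S(x)\le1+\log x$. Split the remaining terms into six subsequences by taking every sixth term. For one of these, $(\tau_k)$ say, the series diverges. After omitting finitely many terms, we have \eqref{sparse} and
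\[
S(x_k)>\tau_k^{1/2}\ge4\log\tau_k+8,\qquad\sum_kS(x_k)/\tau_k=\infty .
\]

The reciprocals of the elements of $\Lambda'=\Lambda\cap[\tau_k,x_k/\tau_k]$ have sum at least $S(x_k)-2\log\tau_k-2$. Let $\mu_k''=\max\Lambda'$. The elements greater than $\mu_k''/2$ contribute at most $1$ to this sum. A set of elements, each more than twice the previous one, contributes at most $2/\tau_k$. So there are consecutive elements $\mu_k<\mu_k'\le\mu_k''/2$ of $\Lambda'$ with $\mu_k'\le2\mu_k$. If we take the largest such pair, then the elements from $\mu_k$ onwards contribute at most $2$. Those below $\mu_k$ therefore contribute at least $S(x_k)/2$. Among them we can choose $B_k$ with $\frac12\min\{\tau_k,S(x_k)\}\le S_k\le\tau_k$, and (b) follows.
\end{proof}

We now define $f$. Fix $m_0\in\Lambda$ with $m_0\ge16$. By omitting initial terms, we may assume that $\tau_1$ is large and that $\tau_1\ge2m_0$. The construction proceeds in steps $n=0,1,2,\ldots\,$. At the start of step $n$ we have a number $v_n$ and a polynomial of degree $m_n$. Initially these are $v_0=64\tau_1$ and $e^{-m_0}z^{m_0}$. To {\it adjoin} $\mu$ at step $n$ means to add the term $e^{-2\mu v_n}z^\mu$.

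The steps are grouped into stages. Stage $k$ begins with a step $n=n(k)$, where $n(1)=0$, at the start of which
\begin{equation}\label{start}
64\tau_k\le v_n\le128\tau_k,\quad m_n\le\tau_k/2,
\end{equation}
and all exponents present other than $m_n$ are at most $m_n/2$.
\begin{itemize}
\item At step $n=n(k)$, take $Q$ from Lemma~\ref{block} with $m=m_n$ and $B=B_k$. Replace the leading term $az^{m_n}$ by $ae^{m_nv_n}Q(e^{-v_n}z)$, which only adds new terms. Then adjoin $\mu_k$, and put $v_{n+1}=m_n(v_n-S_k)$.
\item At every other step, put $v_{n+1}=m_nv_n$. Adjoin $\mu_k'$ at step $n(k)+\alpha$ and $\mu_k''$ at step $n(k)+\alpha+\beta$. Put $n(k+1)=n(k)+\alpha+\beta+1$.
\end{itemize}

The integers $\alpha,\beta\ge1$ are chosen as follows. We have
\[
v_{n(k+1)}=v_{n(k)+1}\,\mu_k^\alpha(\mu_k')^\beta\quad\text{and}\quad v_{n(k)+1}\le64\tau_k^2\le x_k .
\]
Let $Z=64\tau_{k+1}/v_{n(k)+1}$, and let $N$ be the largest integer with $\mu_k^N<Z$. By \eqref{sparse}, $N-1\ge x_k^2\ge\mu_k^2$. The numbers $\mu_k^{N-\beta}(\mu_k')^\beta$, $0\le\beta\le N-1$, increase by factors of at most $2$. The first is less than $Z$, and the last is at least $\mu_k^N(1+1/\mu_k)^{\mu_k^2}\ge\mu_k^{N+1}\ge Z$. So one of them, with $\beta\ge1$, lies in $[Z,2Z]$. We take this $\beta$ and $\alpha=N-\beta$. The conditions for the start of stage $k+1$ then hold.

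Let $f(z)=\sum a_\lambda z^\lambda$ be the sum of all the terms. Its coefficients are real and its exponents are in $\Lambda$. Note that
\begin{equation}\label{ratio}
8\le m_n/2\le v_{n+1}/v_n\le m_n .
\end{equation}

\begin{lemma}\label{intervals}
We have $f\in\EE(\Lambda,\Phi)$. Moreover, if $x\in\R$, $n\ge0$ and $|x|\le e^{v_n}$, then $|f(x)|\le e^{v_{n+1}}$.
\end{lemma}

\begin{proof}
Every term added at step $n$ satisfies
\begin{equation}\label{coeff}
|a_\lambda|\le e^{-\lambda v_n/4}.
\end{equation}
This is clear for adjoined terms. For $\lambda\in B_k$ we have $\lambda\ge2m_n$, so $|a_\lambda|\le e^{\lambda(6+8S_k-v_n/2)}$, and \eqref{coeff} follows from \eqref{start}. Thus $f$ is a \tef, and $|a_\lambda|\le e^{-\lambda}$ for all $\lambda$.

Consider a term added in stage $k$. If $r\le e^{\tau_k}$, then $|a_\lambda|r^\lambda\le e^{-\lambda}$, by~\eqref{coeff}. If $r\ge e^{\tau_k}$, then $r^\lambda\le\Phi(r)$, because $\lambda\le\psi(\tau_k)/\tau_k$ and $\psi(t)/t$ is non-decreasing. Also $r^{m_0}\le\Phi(r)$ for large $r$. Since $\sum_{\lambda\ge1}e^{-\lambda}<1$, we have $M(r)\le\Phi(r)$ for large $r$.

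As $f$ is even or odd, we may now assume that $0\le x\le e^{v_n}$. A term adjoined at step $n$, or added at a later step, satisfies $|a_\lambda x^\lambda|\le e^{-\lambda}$, by \eqref{ratio} and \eqref{coeff}. A term present at the start of step $n$ has $\lambda v_n\le v_{n+1}$, and so $|a_\lambda x^\lambda|\le e^{-\lambda}e^{v_{n+1}}$, unless $n=n(k)$ and $\lambda=m_n$. In that case, by Lemma~\ref{block}, the sum of this term and those with exponents in $B_k$ has modulus at most
\[
e^{-m_n}e^{m_n(v_n-S_k)}=e^{-m_n}e^{v_{n+1}} .
\]
The result follows on adding these estimates.
\end{proof}

It remains to show that the iterates of $M$ overtake every shift of the sequence $(e^{v_n})$.

\begin{proof}[Proof of Theorem~\ref{main} part (b)]
Write the coefficient of $z^{m_n}$ in $f$ as $e^{-m_n\kappa_n}$, so that $\kappa_n\le2v_{n-1}$ for $n\ge1$. Put $\theta_n=\sum_{i\ge n}\kappa_i/v_i$. We claim that
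\begin{equation}\label{tail}
\theta_nv_n\le36v_{n-1},\quad\text{for }n\ge1 .
\end{equation}
Split the indices $i\ge n$ into maximal runs on which $m_i$, and hence $\kappa_i$, is constant. By \eqref{ratio}, a run that begins at $i$ contributes at most $4v_{i-1}/v_i\le8/m_{i-1}$. For the runs after the first, the numbers $m_{i-1}\ge m_n$ are distinct terms of the sequence $\mu_1,\mu_1',\mu_1'',\mu_2,\ldots\,$, which at least doubles every two terms. So these runs contribute at most $32/m_n\le32v_{n-1}/v_n$. This proves \eqref{tail}.

Put $e_n=S_k/v_n$ if $n=n(k)$, and $e_n=0$ otherwise. Then $v_{n+1}=m_nv_n(1-e_n)$, and $\sum e_n=\infty$, by \eqref{start} and Lemma~\ref{select}. Let $(u_n)_{n\ge n_0}$ be any sequence with $u_{n+1}=\log M(e^{u_n})$. Cauchy's estimate gives $u_{n+1}\ge m_n(u_n-\kappa_n)$, and so
\[
\frac{u_{n+1}}{v_{n+1}}-\theta_{n+1}\ge\frac1{1-e_n}\Bigl(\frac{u_n}{v_n}-\theta_n\Bigr).
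\]
Hence
\begin{equation}\label{overtake}
\text{if }u_n>\theta_nv_n\text{ for some }n,\text{ then }u_n/v_n\to\infty\text{ as }n\to\infty .
\end{equation}

Now take $R$ so large that $\log R>\theta_0v_0$, and let $u_n=\log M^n(R)$. We show by induction that $u_n/v_{n+L}\to\infty$ for every $L\ge0$. For $L=0$ this is \eqref{overtake}. If it holds for $L$, then $u_{n-L-1}>36v_{n-1}\ge\theta_nv_n$ for large $n$. So it holds for $L+1$, by \eqref{overtake} applied to the sequence $(u_{n-L-1})$.

Finally, let $x\in\R$ and choose $N$ with $|x|\le e^{v_N}$. By Lemma~\ref{intervals}, for each $L\ge0$ we have
\[
|f^{n+L}(x)|\le e^{v_{n+L+N}}<M^n(R),\quad\text{for large }n .
\]
Thus $x\notin A(f)$. The set $A(f)$ is non-empty, symmetric in $\R$ and disjoint from $\R$. So it is disconnected, and it contains no \sw.
\end{proof}

\section{Functions of finite order}

We end by deducing the two corollaries.

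\begin{proof}[Proof of Corollary~\ref{finite}]
Let $\rho>0$ and let $\Phi(r)=\exp(r^\rho)$ on $[T,\infty)$, where $T$ is large. Put $X_n=T_n^\rho$. Then $X_{n+1}=\exp(\rho X_n)$ and
\[
\delta_n=\rho\sup_{X_n\le x\le X_{n+1}}\frac{S(x)}{\log x}.
\]
For large $x$ we have $\exp(\rho x)<\exp(e^x)$ and $e^x<\exp(\rho e^{\rho x})$. So each interval $[X_n,X_{n+1}]$ meets a bounded number of the intervals $[E_k,E_{k+1}]$, and conversely. Thus, for every $\rho$, the convergence of $\sum\delta_n$ is equivalent to \eqref{tower}. The result follows from Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fabry}]
{\it (a)} Let $E_n\le x\le E_{n+1}$, where $n$ is large. The terms of $S(x)$ with $k\le\log x$ contribute at most $1+\log\log x$. For the others, $\log^*k\ge n$. Hence
\[
\frac{S(x)}{\log x}\le\frac{1+E_{n-2}}{E_{n-1}}+\frac2{n^\alpha},
\]
and \eqref{tower} holds.

{\it (b)} Let $\lambda_k=k\log^*k$, so that $\lambda_k/k\to\infty$. For large $n$,
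\[
S(E_n)\ge\frac1n\sum_{k\le E_n/n}\frac1k\ge\frac{\log E_n}{2n}.
\]
So \eqref{tower} fails, and Theorem~\ref{main} part (b), with $\Phi(r)=e^r$, provides the required function.
\end{proof}

Our method does not give the best constant in Theorem~\ref{regular}. The function $\cos z^{k/2}$, $k\in\N$, has $\rho=k/2$ and $\Delta=1/k$, and has regular growth of every exponent. It is bounded on the positive real axis, so $A_R(f)$ is not a \sw, by \cite[Theorem 1.8]{RS12}. Hence $c\le1/2$.\\

{\bf Question} Does Theorem~\ref{regular} hold with $c=1/2$?

\end{document}
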